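\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bR{\mathbb{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cS{\mathcal{S}}
\newcommand\cU{\mathcal{U}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Stochastic mean curvature flow]
{Stochastic mean curvature flow past singularities
and set-valued duals of diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

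\keywords{Maximum principle, stochastic mean curvature flow, evolving sets,
Pitman's theorem, strong stationary times, fattening}
\subjclass[2020]{60H15, 53E10, 60J60}

\begin{abstract}
A maximum principle is proved for the stochastic mean curvature flow
associated with a nonexplosive, possibly degenerate, diffusion on a
manifold. It gives global existence and pathwise uniqueness for every Borel
initial set. As an application, the set-valued dual process of
Coulibaly-Pasquier and Miclo is continued past its singularities. We also
show that noise of any intensity prevents fattening for a class of initial
sets in $\bR^{d}$ containing all bounded Lipschitz domains.
\end{abstract}

\maketitle

A hypersurface moving by mean curvature develops singularities, and the
motion of a singular surface need not be unique: the level set solution can
fatten, that is, acquire interior points \cite{ES}. Noise is expected to
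remove this ambiguity. In the simplest model the boundary of a set $A_{t}$
moves along its outer normal by
\begin{equation}\label{smcf}
-\tfrac12H\,dt+\varepsilon\circ dw_{t},
\end{equation}
where $H$ is the sum of the principal curvatures and $w_{t}$ is a
one-dimensional Wiener process. This paper is about continuing such a motion,
in a unique way, for all times.

For $\varepsilon=1$ the question also belongs to the theory of Markov
processes. A finite Markov chain has a set-valued dual: a process of sets
such that, given its past, the chain has the stationary law conditioned on
the current set. These are the duals of Diaconis and Fill \cite{DF} and, up
to a change of measure, the evolving sets of Morris and Peres \cite{MP}. For
Brownian motion on the line a dual is provided by Pitman's theorem \cite{Pi}.
Coulibaly-Pasquier and Miclo \cite{CM} found that on a Riemannian manifold
the dual of Brownian motion is \eqref{smcf} with $\varepsilon=1$ and an
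additional drift, and that its volume is a time-changed three-dimensional
Bessel process. They treat elliptic diffusions and smooth initial domains,
and their process is stopped before singularities appear. They leave open
the problem of constructing it for all times and of starting it from a point.
To our knowledge, global results were available only in dimension one
\cite{FL}, \cite{Mi1}, \cite{Mi2}, in rotationally symmetric situations
\cite{CM}, \cite{ACM1}, and for planar convex sets with enough symmetries
\cite{ACM2}.

We solve this problem. The flow with $\varepsilon=1$ is shown to exist
globally and to be pathwise unique for every Borel initial set and every
nonexplosive diffusion driven by smooth vector fields. No curvature bound and
no ellipticity are needed. Under H\"ormander's condition the dual can be
started from a point, and on a compact manifold it covers the whole space at
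a strong stationary time.

For general $\varepsilon$ the level set equation for \eqref{smcf} in
$\bR^{d}$ was solved by Lions and Souganidis \cite{LS}, but their theory does
not exclude fattening. The selection of a single surface by noise was studied
in \cite{DLN} and \cite{SY} for particular configurations, such as two
touching circles. Weak solutions for graphs are constructed in \cite{HRR} and
\cite{DHR}. As a complement to the main result, we prove that for every
$\varepsilon>0$ and in every dimension there is almost surely no fattening if
the initial set is, for instance, a finite union of bounded Lipschitz
domains.

Our starting point is Krylov's paper \cite{Kr}. There the maximum principle
is obtained by mollifying in space and applying It\^o's formula to the
positive part of a solution. The It\^o correction is absorbed by the
dissipation, so that neither smoothness of solutions nor strict parabolicity
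is required. The indicator of $A_{t}$ formally satisfies
$du=\frac12\Delta u\,dt+|\nabla u|\,dw_{t}$, an equation in which these two
terms cancel exactly. We use Krylov's formula to construct approximations,
and we carry his argument over to the limit, where the gradients are only
measures and $(u-v)^{+}$ is replaced with $u(1-v)$. For this we borrow the
doubling of variables \cite{Kz} and a commutator estimate in the spirit of
\cite{DL}. The use of $u(1-u)$ to show that a weak limit is an indicator is
familiar from the kinetic theory of conservation laws (see \cite{DV}). The
proof for general $\varepsilon$ shares a feature with \cite{Kr}, the
comparison with barriers on those dyadic scales on which the noise behaves
favorably.

The maximum principle and the existence theorem are stated in Section
\ref{sec main} and proved in Section \ref{sec proof}, with the help of three
lemmas collected in Section \ref{sec aux}. Section \ref{sec dual} deals with
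dual processes. Section \ref{sec fat}, which is independent of the others,
treats arbitrary $\varepsilon$.

Throughout, $M$ is a connected smooth $d$-dimensional manifold without
boundary and $\mu$ is a measure on $M$ with a smooth positive density. We
write $(\phi,f)=\int\phi f\,d\mu$ for a function $f$ and
$(\phi,m)=\int\phi\,dm$ for a measure $m$. A star denotes the formal adjoint
with respect to $\mu$, and $\|\cdot\|_{p}$ is the norm in $L_{p}$. In
Sections \ref{sec main}--\ref{sec dual} sets and functions that agree
$\mu$-almost everywhere are identified. The letters $N$ and $c$ stand for
positive constants whose values are not fixed.

\section{The maximum principle and the flow of sets}\label{sec main}

Let $V_{0},\dots,V_{n}$ be smooth vector fields on $M$ and let
$$
L=\tfrac12\sum_{k=1}^{n}V_{k}^{2}+V_{0}.
$$
Every smooth second-order elliptic diffusion operator can be written in this
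way.

\begin{assumption}\label{as1}
The diffusion generated by $L$ does not explode, whatever its starting point.
\end{assumption}

This assumption is in force in Sections \ref{sec main}--\ref{sec dual}. The
transition semigroup of the diffusion is denoted by $T_{t}$.

For a bounded function $u$, let $V_{k}u$ be the distribution
$\phi\mapsto(V_{k}^{*}\phi,u)$. If $Vu=(V_{1}u,\dots,V_{n}u)$ is an
$\bR^{n}$-valued Radon measure, we denote its variation by $|Vu|$. Given a
Radon measure $m\geq0$, we have that $|Vu|$ exists and $|Vu|\leq m$ if and
only if
\begin{equation}\label{var}
\sum_{k=1}^{n}(V_{k}^{*}\psi^{k},u)\leq(\phi,m)
\quad\text{whenever }\phi,\psi^{k}\in C_{0}^{\infty}(M),\ |\psi|\leq\phi .
\end{equation}
The measure $\sigma_{A}=|VI_{A}|$ is the perimeter measure of the set $A$.
We put $\Per A=\sigma_{A}(M)$, and $\Per A=\infty$ if $\sigma_{A}$ does not
exist.

Let $w_{t}$ be a Wiener process relative to a filtration $\cF_{t}$ satisfying
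the usual conditions. Our equation is
\begin{equation}\label{spde}
du_{t}=Lu_{t}\,dt+|Vu_{t}|\,dw_{t}.
\end{equation}
Denote by $\cU$ the set of Borel functions $u:M\to[0,1]$ with the weak$^{*}$
topology of $L_{\infty}$. It is compact and metrizable. For $\cU$-valued
processes we always take versions that are jointly measurable in
$(\omega,t,x)$.

\begin{definition}\label{def}
Let $\tau\leq\infty$ be a stopping time, $u_{t}$ a continuous adapted
$\cU$-valued process, and $m_{t}$ a predictable process of nonnegative Radon
measures. We call $(u,m)$ a \emph{relaxed solution up to $\tau$} if

(i) almost surely $|Vu_{t}|\leq m_{t}$ for almost all $t\leq\tau$;

(ii) for each $\phi\in C_{0}^{\infty}(M)$, almost surely for all finite
$t\leq\tau$ we have $\int_{0}^{t}(\phi,m_{s})^{2}\,ds<\infty$ and
\begin{equation}\label{weak}
(\phi,u_{t})=(\phi,u_{0})+\int_{0}^{t}(L^{*}\phi,u_{s})\,ds
+\int_{0}^{t}(\phi,m_{s})\,dw_{s}.
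\end{equation}
If in addition $u_{t}=I_{A_{t}}$ for all finite $t\leq\tau$ and
$m_{t}=\sigma_{A_{t}}$ for almost all $t\leq\tau$ (a.s.), we call $A_{t}$ a
\emph{flow up to $\tau$}. When $\tau$ is not mentioned, it is infinite.
\end{definition}

\begin{remark}\label{rem geom}
Let $M$ be Riemannian, $\mu$ its volume, and $L=\frac12\Delta$. For a smooth
domain $A$ with outer normal $\nu$, the measure $\sigma_{A}$ is the surface
measure on $\partial A$. If smooth domains $A_{t}$ move according to
\eqref{smcf} with $\varepsilon=1$, then by the first variation formula
\begin{align*}
d(\phi,I_{A_{t}})&=(\phi,\sigma_{A_{t}})\circ dw_{t}
-\tfrac12(H\phi,\sigma_{A_{t}})\,dt\\
&=(\phi,\sigma_{A_{t}})\,dw_{t}
+\tfrac12(\partial_{\nu}\phi,\sigma_{A_{t}})\,dt
=(\phi,\sigma_{A_{t}})\,dw_{t}+\tfrac12(\Delta\phi,I_{A_{t}})\,dt .
\end{align*}
Thus the curvature drops out and $A_{t}$ is a flow in our sense. This
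computation underlies \cite{CM}.
\end{remark}

The maximum principle takes the following form. The initial values in it may
be random.

\begin{theorem}\label{th max}
Let $(u,m)$ and $(v,m')$ be relaxed solutions up to $\tau$ such that
$u_{0}(1-v_{0})=0$ (a.s.). Then almost surely $u_{t}(1-v_{t})=0$ for all
finite $t\leq\tau$.
\end{theorem}

Our main result is deduced from it.

\begin{theorem}\label{th flow}
Let $A\subset M$ be a Borel set.

(i) There is a flow $A_{t}$, $t\in[0,\infty)$, with $A_{0}=A$, which is
adapted to the completed filtration of $w$. Almost surely $I_{A_{t}}$ is
continuous in $t$ as an $L_{1,loc}$-valued function.

(ii) If $(u,m)$ is any relaxed solution up to $\tau$ with $u_{0}=I_{A}$,
then almost surely $u_{t}=I_{A_{t}}$ for all finite $t\leq\tau$ and
$m_{t}=\sigma_{A_{t}}$ for almost all $t\leq\tau$.

(iii) For each $t$ we have $P(x\in A_{t})=T_{t}I_{A}(x)$ for almost all $x$.
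\end{theorem}

\begin{corollary}\label{cor}
Let $A_{t}$ and $B_{t}$ be the flows starting from $A$ and $B$. If
$A\subset B$, then almost surely $A_{t}\subset B_{t}$ for all $t$. In
general,
$$
P(x\in A_{t}\setminus B_{t})\leq T_{t}I_{A\setminus B}(x)\quad\text{(a.e.)}.
$$
\end{corollary}

The first assertion is a case of Theorem \ref{th max}. It shows that
$(A\cup B)_{t}$ contains both $A_{t}$ and $B_{t}$, so that the probability in
question is at most $T_{t}I_{A\cup B}-T_{t}I_{B}$.

\begin{remark}
By (ii) the flow coincides with any smooth solution for as long as the latter
exists. By Corollary \ref{cor}, if $\mu(\partial A)=0$, then approximating
$A$ from inside and from outside leads to the same flow. Finally, the
equality $m_{t}=\sigma_{A_{t}}$ says that no perimeter is lost in the limit
of our approximations. In the deterministic theory of solutions with finite
perimeter a property of this kind is imposed as a hypothesis \cite{LuS}.
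\end{remark}

\section{Auxiliary results}\label{sec aux}

Fix relatively compact open sets $G_{j}\uparrow M$ with smooth boundaries
such that $\bar G_{j}\subset G_{j+1}$. Also fix
$\zeta_{j}\in C_{0}^{\infty}(G_{j+1})$ such that $0\leq\zeta_{j}\leq1$ and
$\zeta_{j}=1$ on $G_{j}$. If $M$ is compact, take $G_{j}=M$.

We use the following standard consequence of the smoothness of stochastic
flows \cite{Ku}. Let $\cA=\frac12\sum_{k}Y_{k}^{2}+Y_{0}+a$, where the vector
fields $Y_{k}$ and the function $a$ are smooth and vanish outside a compact
set $K$. Let $e^{t\cA}$ be the corresponding Feynman--Kac semigroup, which
preserves positivity. Then, for $\phi\in C_{0}^{\infty}(M)$, the function
$e^{t\cA}\phi$ is smooth in $(t,x)$, equals $\phi$ outside $K$, and satisfies
$\partial_{t}e^{t\cA}\phi=\cA e^{t\cA}\phi$.

The operator $\cA^{*}$ is of the same type. By differentiating
$(e^{s\cA^{*}}\phi,e^{(t-s)\cA}f)$ in $s$ we find that
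\begin{equation}\label{adj}
(e^{t\cA^{*}}\phi,f)=(\phi,e^{t\cA}f)
\end{equation}
for $f\in C_{0}^{\infty}(M)$, and hence for all bounded Borel $f$. All this
applies to $\cA=\zeta_{j}^{2}(L-\lambda)$, $\lambda\geq0$, with
$Y_{k}=\zeta_{j}V_{k}$ for $k\geq1$.

\begin{lemma}\label{lem lin}
(i) There are smooth functions $h_{j}$ such that $0\leq h_{j}\leq1$,
$1-h_{j}\in C_{0}^{\infty}(M)$, $Lh_{j}\leq h_{j}$, and $h_{j}\to0$
pointwise.

(ii) If $f$ is a bounded Borel function, $\lambda>0$, and $Lf\geq\lambda f$
in the sense of distributions, then $f\leq0$.

(iii) For a bounded Borel $f$, the function $f_{t}=T_{t}f$ is the only
bounded measurable one such that
\begin{equation}\label{heat}
(\phi,f_{t})=(\phi,f)+\int_{0}^{t}(L^{*}\phi,f_{s})\,ds,
\quad t\geq0,\ \phi\in C_{0}^{\infty}(M).
\end{equation}
\end{lemma}

Proof. Put $\cA=\zeta_{j}^{2}(L-\lambda)$. The diffusions generated by $L$
and $\zeta_{j}^{2}L$ agree up to the first exit time $\gamma_{j}$ from
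$G_{j}$, and $\gamma_{j}\to\infty$ by Assumption \ref{as1}. Therefore, for
$\lambda>0$,
\begin{equation}\label{small}
0\leq e^{j\cA}1(x)\leq E_{x}e^{-\lambda(j\wedge\gamma_{j})}\to0
\quad\text{as }j\to\infty .
\end{equation}

(i) Take $\lambda=1$ and
$h_{j}=e^{j\cA}1=1-\int_{0}^{j}e^{s\cA}\zeta_{j}^{2}\,ds$. Then
$\cA h_{j}=-e^{j\cA}\zeta_{j}^{2}\leq0$. Hence $Lh_{j}\leq h_{j}$ where
$\zeta_{j}\neq0$ and, by continuity, on $\supp\zeta_{j}$. Outside this set
$h_{j}=1$.

(ii) For $0\leq\phi\in C_{0}^{\infty}(M)$,
$$
\frac{d}{dt}(e^{t\cA^{*}}\phi,f)
=\big((L^{*}-\lambda)(\zeta_{j}^{2}e^{t\cA^{*}}\phi),f\big)\geq0 .
$$
By \eqref{adj} we get $f\leq e^{j\cA}f\leq\sup|f|\,e^{j\cA}1$ (a.e.), and
\eqref{small} applies.

(iii) Take $\lambda=0$ and $j$ so large that $\supp\phi\subset G_{j}$. Then
\eqref{heat} holds for $e^{t\cA}f$, first if $f\in C_{0}^{\infty}(M)$ and then
if $f$ is bounded and Borel. Since
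$|e^{t\cA}f-T_{t}f|\leq2\sup|f|\,P_{x}(\gamma_{j}\leq t)$, it holds for
$T_{t}f$. If $g_{t}$ is the difference of two solutions, then
$g=\int_{0}^{\infty}e^{-\lambda t}g_{t}\,dt$ satisfies $Lg=\lambda g$. By (ii)
it vanishes for every $\lambda>0$. As $(\phi,g_{t})$ is continuous in $t$, we
obtain $g_{t}=0$. \qed

\medskip
The stochastic integral in \eqref{weak} is bounded by
$\|\phi\|_{1}+t\|L^{*}\phi\|_{1}$. It is thus a martingale up to $\tau$, and
for any relaxed solution, compact $K$, and finite $t$
\begin{equation}\label{mass}
E\int_{0}^{t\wedge\tau}m_{s}(K)^{2}\,ds<\infty .
\end{equation}
The next lemma replaces It\^o's formula for the positive part.

\begin{lemma}\label{lem prod}
Let $(u,m)$ and $(v,m')$ be relaxed solutions up to $\tau$.

(i) For any bounded stopping time $\gamma\leq\tau$ and
$0\leq\phi\in C_{0}^{\infty}(M)$,
\begin{equation}\label{prod}
\Theta:=E(\phi,u_{\gamma}v_{\gamma})-E(\phi,u_{0}v_{0})
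-E\int_{0}^{\gamma}(L^{*}\phi,u_{s}v_{s})\,ds\geq0 .
\end{equation}

(ii) If almost surely $u_{t}$ is an indicator for all finite $t\leq\tau$,
then almost surely $m_{t}=|Vu_{t}|$ for almost all $t\leq\tau$.
\end{lemma}

Proof. (i) By a partition of unity we may assume that $\phi$ is supported in
a chart, which we identify with $\bR^{d}$. If $\mu=\varrho\,dx$ there, we
multiply test functions by $\varrho$ and divide $m$ and $m'$ by $\varrho$.
This allows us to assume that $\mu$ is Lebesgue measure in the chart.

Denote by $\langle\cdot,\cdot\rangle$ the pairing on
$\bR^{2d}=\{(x,y)\}$. For $\Psi\in C_{0}^{\infty}(\bR^{2d})$ we have
\begin{multline}\label{double}
E\langle\Psi,u_{\gamma}\otimes v_{\gamma}\rangle
-E\langle\Psi,u_{0}\otimes v_{0}\rangle\\
=E\int_{0}^{\gamma}\big[\langle(L_{x}^{*}+L_{y}^{*})\Psi,
u_{s}\otimes v_{s}\rangle+\langle\Psi,m_{s}\otimes m'_{s}\rangle\big]\,ds .
\end{multline}
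Indeed, for $\Psi=\phi_{1}(x)\phi_{2}(y)$ this is It\^o's product rule. Any
$\Psi$ is a $C^{2}$-limit of finite sums of such products supported in a
fixed compact set, and \eqref{mass} allows us to pass to the limit.

Introduce the generator of the two-point motion
$$
\cG=L_{x}+L_{y}+\sum_{k=1}^{n}V_{k,x}V_{k,y}
=\tfrac12\sum_{k=1}^{n}(V_{k,x}+V_{k,y})^{2}+V_{0,x}+V_{0,y}.
$$
Let $\Psi\geq0$. The densities of $Vu_{s}$ and $Vv_{s}$ with respect to their
variations are unit vectors, and so
$$
\sum_{k=1}^{n}\langle V^{*}_{k,x}V^{*}_{k,y}\Psi,u_{s}\otimes v_{s}\rangle
=\sum_{k=1}^{n}\langle\Psi,V_{k}u_{s}\otimes V_{k}v_{s}\rangle
\leq\langle\Psi,|Vu_{s}|\otimes|Vv_{s}|\rangle .
$$
Consequently, the integrand in \eqref{double} is not less than
\begin{equation}\label{lower}
\langle\cG^{*}\Psi,u_{s}\otimes v_{s}\rangle+\langle\Psi,\beta_{s}\rangle,
\qquad\beta_{s}:=m_{s}\otimes m'_{s}-|Vu_{s}|\otimes|Vv_{s}|\geq0 .
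\end{equation}

We now concentrate $\Psi$ on the diagonal. In the variables $x$ and $z=y-x$
the field $V_{k,x}+V_{k,y}$ becomes $V_{k}+Z_{k}$, where $V_{k}$ acts in $x$
and
$$
Z_{k}=\sum_{i}\big(V_{k}^{i}(x+z)-V_{k}^{i}(x)\big)\partial_{z^{i}} .
$$
Take a nonnegative $\kappa\in C_{0}^{\infty}(\bR^{d})$ with unit integral,
which is positive on $[-1,1]^{d}$. For $\delta\in(0,1]$ put
$\kappa_{\delta}(z)=\delta^{-d}\kappa(z/\delta)$ and
$\Psi_{\delta}=\phi(x)\kappa_{\delta}(z)$. Then
$\cG^{*}\Psi_{\delta}=\kappa_{\delta}(z)L^{*}\phi(x)+r_{\delta}(x,z)$, where
$$
r_{\delta}=\Big[\tfrac12\sum_{k=1}^{n}
(V_{k}^{*}Z_{k}^{*}+Z_{k}^{*}V_{k}^{*}+Z_{k}^{*}Z_{k}^{*})
+Z_{0}^{*}\Big]\Psi_{\delta}.
$$
The functions $(V_{k}^{i}(x+\delta\xi)-V_{k}^{i}(x))/\delta$ are smooth in
$(\delta,x,\xi)$, including at $\delta=0$. Hence $V_{k}^{*}$ and $Z_{k}^{*}$
preserve the class of functions $\delta^{-d}F(\delta,x,z/\delta)$ with $F$
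smooth and compactly supported in $[0,1]\times\bR^{2d}$. It follows that
$$
|r_{\delta}(x,z)|\leq N\delta^{-d}I_{\supp\phi}(x)I_{|z|\leq N\delta}.
$$
Furthermore, $\int r_{\delta}(x,z)\,dz=0$, because $Z_{k}^{*}$ produces a
divergence in $z$ and $V_{k}^{*}$ commutes with integration in $z$. Therefore
$$
\langle r_{\delta},u_{s}\otimes v_{s}\rangle
=\iint r_{\delta}(x,z)u_{s}(x)\big(v_{s}(x+z)-v_{s}(x)\big)\,dx\,dz .
$$
This expression is bounded by a constant. It tends to zero as
$\delta\downarrow0$, since translations are continuous in $L_{1,loc}$. For
the same reason
$\langle\Psi_{\delta},u_{s}\otimes v_{s}\rangle\to(\phi,u_{s}v_{s})$
boundedly, and likewise with $L^{*}\phi$ in place of $\phi$. Now
\eqref{double} and \eqref{lower} yield
\begin{equation}\label{defect}
\Theta\geq\limsup_{\delta\downarrow0}
E\int_{0}^{\gamma}\langle\Psi_{\delta},\beta_{s}\rangle\,ds\geq0 .
\end{equation}

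(ii) Take $(v,m')=(u,m)$. Since $u_{t}^{2}=u_{t}$, equation \eqref{weak}
gives $\Theta=0$. Put $e_{s}=m_{s}-|Vu_{s}|\geq0$ and notice that
$\beta_{s}\geq e_{s}\otimes e_{s}$. Let $C$ be a half-open unit cube in a
chart, with edges parallel to the axes, and let $\phi\geq1$ on $C$. Divide
$C$ into $l^{d}$ cubes $C_{i}$ with edge $1/l$. Then
$$
\langle\Psi_{1/l},\beta_{s}\rangle\geq c\,l^{d}\sum_{i}e_{s}(C_{i})^{2}
\geq c\,e_{s}(C)^{2},\qquad c=\min_{[-1,1]^{d}}\kappa .
$$
By \eqref{defect} we have $E\int_{0}^{\gamma}e_{s}(C)^{2}\,ds=0$, and
countably many such cubes cover $M$. \qed

\medskip
To construct approximate solutions, fix a Riemannian metric on $M$ whose
volume is $\mu$, and let $\Delta$ be its Laplacian.

\begin{lemma}\label{lem appr}
For each Borel $A$ and each $j\geq1$ there is a process $u^{j}_{t}$, adapted
to the completed filtration of $w$, with paths in
$C([0,T],L_{2}(G_{j}))\cap L_{2}([0,T],W^{1}_{2}(G_{j}))$ for all finite $T$,
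such that $0\leq u^{j}_{t}\leq1$ and, for $\phi\in C_{0}^{\infty}(G_{j})$,
\begin{equation}\label{appr}
(\phi,u^{j}_{t})=(\phi,I_{A})
+\int_{0}^{t}(L^{*}\phi+j^{-1}\Delta\phi,u^{j}_{s})\,ds
+\int_{0}^{t}(\phi,|Vu^{j}_{s}|)\,dw_{s}.
\end{equation}
\end{lemma}

Proof. Let $M_{j}$ be a compact manifold without boundary containing
$G_{j+1}$ as an open subset (the double of $\bar G_{j+1}$, or $M$ itself if
it is compact). Give it a metric that agrees with that of $M$ near
$\supp\zeta_{j}$. In this proof all norms and pairings refer to $M_{j}$, and
$|Vf|$ is regarded as a function. Put
$$
\cA=\zeta_{j}^{2}L+j^{-1}\Delta
=-\tfrac12\sum_{k=1}^{n}(\zeta_{j}V_{k})^{*}\zeta_{j}V_{k}+Y+j^{-1}\Delta,
\qquad\cB f=\zeta_{j}|Vf|,
$$
where $Y$ is a smooth vector field. For $f\in W^{1}_{2}$,
\begin{equation}\label{coerc}
2(f,\cA f)+\|\cB f\|_{2}^{2}\leq-2j^{-1}\|\nabla f\|_{2}^{2}+N\|f\|_{2}^{2}.
\end{equation}
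The operator $\cA:W^{1}_{2}\to W^{-1}_{2}$ is linear and bounded, and
$|\cB f-\cB g|\leq\cB(f-g)$. Thus \eqref{coerc} gives the coercivity and
monotonicity conditions of \cite{KR}. By the existence theorem proved there,
the problem
$$
du_{t}=\cA u_{t}\,dt+\cB u_{t}\,dw_{t},\qquad u_{0}=I_{A\cap G_{j}},
$$
has an adapted solution with paths in
$C([0,T],L_{2})\cap L_{2}([0,T],W^{1}_{2})$. Its restriction to $G_{j}$
satisfies \eqref{appr}.

It remains to show that $0\leq u\leq1$. Lemma 2.5 of \cite{Kr} says the
following. Let $dh=(f+\dive F)\,dt+g\,dw_{t}$ in a Euclidean domain in the
sense of distributions, where $h,\nabla h,f,F,g$ are adapted and square
integrable in $(t,x)$ on finite time intervals and $h_{0}\in L_{2}$. Then,
for $0\leq\phi\in C_{0}^{\infty}$,
$$
d\|\phi h^{+}\|_{2}^{2}=\big[2(\phi^{2}h^{+},f+\dive F)
+\|\phi gI_{h>0}\|_{2}^{2}\big]\,dt+2(\phi^{2}h^{+},g)\,dw_{t}.
$$
Both $h=u-1$ and $h=-u$ satisfy $dh=\cA h\,dt\pm\cB h\,dw_{t}$. Take a finite
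partition of unity $\sum\phi_{i}^{2}=1$ subordinate to charts of $M_{j}$.
Apply the formula with $\phi$ equal to $\phi_{i}$ times the square root of
the volume density, and sum over $i$. Since
$\nabla h^{+}=I_{h>0}\nabla h$, we see from \eqref{coerc} that the drift of
$\|h^{+}\|_{2}^{2}$ equals
$$
2(h^{+},\cA h^{+})+\|\cB h^{+}\|_{2}^{2}\leq N\|h^{+}\|_{2}^{2}.
$$
Hence $e^{-Nt}\|h_{t}^{+}\|_{2}^{2}$ is a nonnegative local supermartingale
starting at zero, and it vanishes. \qed

\section{Proof of Theorems \ref{th max} and \ref{th flow}}\label{sec proof}

{\bf Proof of Theorem \ref{th max}}. Put $g_{t}=u_{t}(1-v_{t})\geq0$. Take
expectations in \eqref{weak} and subtract \eqref{prod}. We get
\begin{equation}\label{sub}
E(\phi,g_{\gamma})\leq E\int_{0}^{\gamma}(L^{*}\phi,g_{s})\,ds
\end{equation}
for all bounded stopping times $\gamma\leq\tau$ and
$0\leq\phi\in C_{0}^{\infty}(M)$. With $\gamma=t\wedge\tau$ this shows that
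$q_{t}=Eg_{t}I_{t<\tau}$ satisfies
$(\phi,q_{t})\leq\int_{0}^{t}(L^{*}\phi,q_{s})\,ds$. Hence the bounded
nonnegative function $f=\int_{0}^{\infty}e^{-t}q_{t}\,dt$ satisfies
$Lf\geq f$, and $f=0$ by Lemma \ref{lem lin}.

The right-hand side of \eqref{sub} is therefore zero. Thus the predictable
process $(\phi,g_{t\wedge\tau})$ vanishes almost surely at each bounded
stopping time. By the section theorem it is indistinguishable from zero. To
finish, take $\phi=\zeta_{j}$, $j=1,2,\dots$. \qed

\medskip
{\bf Proof of Theorem \ref{th flow}}. \emph{A relaxed solution.} We work with
the completed filtration of $w$. Extend the functions $u^{j}$ from Lemma
\ref{lem appr} by zero outside $G_{j}$. Along a subsequence they converge
weakly$^{*}$ in $L_{\infty}(\Omega\times[0,\infty)\times M)$ to a predictable
$u$ with $0\leq u\leq1$.

Let $\cH$ be the Hilbert space of real predictable processes with finite norm
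$(E\int_{0}^{\infty}e^{-t}g_{t}^{2}\,dt)^{1/2}$. The map
$g\mapsto\int_{0}^{\cdot}g_{s}\,dw_{s}$ is an isometry of $\cH$ into itself.
For each $\phi\in C_{0}^{\infty}(M)$ all terms of \eqref{appr} other than the
stochastic integral converge weakly in $\cH$. Hence so does the stochastic
integral, and $(\phi,|Vu^{j}|)$ converges weakly in $\cH$ to some
$\ell(\phi)$. The map $\ell$ is linear and positive. In particular,
$|\ell(\phi)|\leq\ell(\zeta_{i})\sup|\phi|$ if $\supp\phi\subset G_{i}$.

Choose a countable $\mathbb{Q}$-linear space $\cD\subset C_{0}^{\infty}(M)$
that contains each $\zeta_{i}$ and a uniformly dense subset of each
$C_{0}^{\infty}(G_{i})$. For almost all $(\omega,t)$ the functional
$\ell_{t}$ is positive and $\mathbb{Q}$-linear on $\cD$. By the Riesz theorem
and the last inequality, there is a predictable process of Radon measures
$m_{t}\geq0$ such that $\ell(\phi)=(\phi,m)$ in $\cH$ for every
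$\phi\in C_{0}^{\infty}(M)$.

For fixed $(\phi,\psi)$ and large $j$, inequality \eqref{var} holds for
$(u^{j}_{t},|Vu^{j}_{t}|)$. Being linear, it is inherited by the weak limit.
It suffices to check \eqref{var} for countably many pairs $(\phi,\psi)$, and
so $|Vu_{t}|\leq m_{t}$ for almost all $(\omega,t)$.

We have also obtained \eqref{weak}, with $u_{0}=I_{A}$, for almost all
$(\omega,t)$. Its right-hand side is continuous in $t$ and $\cU$ is compact.
Therefore, almost surely for every $t$ there is a unique element of $\cU$
whose pairings with $\phi\in\cD$ are given by this right-hand side. This
defines a continuous adapted version of $u$, for which $(u,m)$ is a relaxed
solution.

\emph{It is a flow.} Since $u_{0}(1-u_{0})=0$, Theorem \ref{th max} with
$v=u$ shows that almost surely $u_{t}$ is the indicator of a set $A_{t}$ for
all $t$. By Lemma \ref{lem prod} (ii), $m_{t}=\sigma_{A_{t}}$ for almost all
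$t$. By weak$^{*}$ continuity,
$$
(\zeta_{j},|u_{s}-u_{t}|)=(\zeta_{j},u_{s}+u_{t}-2u_{s}u_{t})\to0
\quad\text{as }s\to t .
$$
This proves (i).

To get (ii), apply Theorem \ref{th max} to the given solution and the flow,
in both orders, and then use Lemma \ref{lem prod} (ii). Finally,
$EI_{A_{t}}$ satisfies \eqref{heat} with $f=I_{A}$, which gives (iii). \qed

\section{Dual processes}\label{sec dual}

In this section $\mu$ is an invariant measure. More precisely, we add the
following.

\begin{assumption}\label{as2}
We have $L^{*}1=0$, and the diffusion generated by $L^{*}$ does not explode.
\end{assumption}

Here $L^{*}$ has the same form as $L$ and differs from it only in $V_{0}$. We
denote its semigroup by $T_{t}^{*}$ and construct a dual for the diffusion
generated by $L^{*}$. The assumptions on $L$ and $L^{*}$ are symmetric, so
this is only a choice of notation.

Let $\cS$ be the Polish space of sets of finite measure with distance
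$\mu(A\triangle B)$, and let $\cS_{+}=\{A\in\cS:\mu(A)>0\}$. For
$A\in\cS_{+}$ put $\pi_{A}=\mu(\cdot\cap A)/\mu(A)$. Up to the normalization
of time, the equation of \cite{CM} reads, in weak form,
\begin{equation}\label{dual}
d(\phi,I_{D_{t}})=(L^{*}\phi,I_{D_{t}})\,dt
+(\phi,\sigma_{D_{t}})\Big(db_{t}+\frac{\Per D_{t}}{\mu(D_{t})}\,dt\Big),
\quad\phi\in C_{0}^{\infty}(M),
\end{equation}
where $b_{t}$ is a Wiener process. By a solution we mean a continuous adapted
$\cS_{+}$-valued process, on some filtered probability space, that satisfies
\eqref{dual} and
$$
\theta_{t}:=\int_{0}^{t}(\Per D_{s})^{2}\,ds<\infty\quad\text{(a.s.)},
\quad t\geq0 .
$$

\begin{theorem}\label{th dual}
Let $A\in\cS_{+}$.

(i) Equation \eqref{dual} has a solution on $[0,\infty)$ with $D_{0}=A$. It
is unique in law and is a Markov process.

(ii) One can construct $D$ together with a continuous $M$-valued process $X$,
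which is Markov with semigroup $T_{t}^{*}$ relative to the filtration
generated by $(X,D)$, in such a way that for every $t$
\begin{equation}\label{link}
P(X_{t}\in\cdot\mid D_{s},\,s\leq t)=\pi_{D_{t}}\quad\text{(a.s.)}.
\end{equation}

(iii) Possibly on a larger probability space,
$\mu(D_{t})=R_{\theta_{t}}$ for all $t$, where $R$ is a three-dimensional
Bessel process.
\end{theorem}

\begin{theorem}\label{th point}
Assume that $V_{1},\dots,V_{n}$ and their iterated brackets span the tangent
space at every point.

(i) For each $x\in M$ there is a continuous $\cS_{+}$-valued Markov process
$D_{t}$, $t>0$, with the same transition function as in Theorem
\ref{th dual}, such that almost surely $\pi_{D_{t}}\to\delta_{x}$ weakly and
$\mu(D_{t})\to0$ as $t\downarrow0$. Assertions (ii) and (iii) of Theorem
\ref{th dual} hold for it for $t>0$, with $X_{0}=x$ and $R_{0}=0$.

(ii) Let $M$ be compact and $\mu(M)=1$. Put
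$J(r)=\inf\{\Per B:\mu(B)=r\}$. Whether $D$ starts from a set or from a
point, the time $\tau_{M}=\inf\{t>0:D_{t}=M\}$ satisfies
\begin{equation}\label{cover}
E\tau_{M}\leq2\int_{0}^{1}\frac{r(1-r)}{J^{2}(r)}\,dr<\infty .
\end{equation}
It is a strong stationary time: $X_{\tau_{M}}$ has law $\mu$ and is
independent of $\tau_{M}$.
\end{theorem}

\begin{remark}
The hypothesis of Theorem \ref{th point} holds for every elliptic diffusion.
For Brownian motion on a circle of length one, an arc growing from a point
gives equality in \eqref{cover}, both sides being $1/12$. We do not claim
that the law of the process started from a point is unique, nor that
$\partial D_{t}$ has any regularity beyond finite perimeter for almost all
$t$.
\end{remark}

We begin with the volume of the flow from Theorem \ref{th flow}.

\begin{lemma}\label{lem vol}
For nonnegative Borel $f,g$ we have $(g,T_{t}f)=(T_{t}^{*}g,f)$. If
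$A\in\cS$, then $A_{t}$ is a continuous $\cS$-valued Markov process,
$\mu(A_{t})$ is a martingale, and
\begin{equation}\label{vol}
d\mu(A_{t})=\Per A_{t}\,dw_{t}.
\end{equation}
Moreover, for $A,B\in\cS$ and $\delta>0$,
\begin{equation}\label{stab}
E\mu(A_{t}\triangle B_{t})\leq\mu(A\triangle B),\quad
P\big(\sup_{t}\mu(A_{t}\triangle B_{t})>\delta\big)
\leq\delta^{-1}\mu(A\triangle B).
\end{equation}
\end{lemma}

Proof. Since $L^{*}\zeta_{j}^{2}=0$ on $G_{j}$, there are
$a_{j}\in C_{0}^{\infty}(M)$ that vanish on $G_{j-1}$ and satisfy
$a_{j}\geq(L^{*}\zeta_{j}^{2})^{+}$. For $\cA=\zeta_{j}^{2}L-a_{j}$ both
$e^{t\cA}$ and $e^{t\cA^{*}}$ are sub-Markov. In the absence of explosions
they converge pointwise on bounded functions to $T_{t}$ and $T_{t}^{*}$. Now
\eqref{adj} gives the first assertion for $f,g\in C_{0}^{\infty}(M)$, and
hence in general. In particular, $(1,T_{t}f)=(1,f)$.

Let $u_{t}=I_{A_{t}}$ and $F\in\cF_{s}$. By Lemma \ref{lem lin} (iii),
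$EI_{F}u_{s+t}=T_{t}EI_{F}u_{s}$. By integrating over $M$ we see that
$\mu(A_{t})$ is a martingale. It is adapted to $w$, and thus has a continuous
modification $v_{t}$ with $dv_{t}=\alpha_{t}\,dw_{t}$.

Take $h_{j}$ from Lemma \ref{lem lin} (i) applied to $L^{*}$, and put
$Y^{j}_{t}=v_{t}-(1-h_{j},u_{t})$. This process is continuous and equals
$(h_{j},u_{t})\geq0$ almost surely for each $t$. By \eqref{weak} its drift is
$(L^{*}h_{j},u_{t})\leq(h_{j},u_{t})$. Therefore
$$
0\leq e^{-t}Y^{j}_{t}\leq(h_{j},I_{A})
+\int_{0}^{t}e^{-s}\big[\alpha_{s}-(1-h_{j},\sigma_{A_{s}})\big]\,dw_{s}.
$$
On the right we have nonnegative continuous local martingales whose initial
values tend to zero. Their suprema, and hence their quadratic variations,
tend to zero in probability. On the other hand, by Fatou's lemma
$(1-h_{j},u_{t})\to\mu(A_{t})$ and $(1-h_{j},\sigma_{A_{t}})\to\Per A_{t}$.
We conclude that almost surely $\mu(A_{t})=v_{t}$ for all $t$ and
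$\Per A_{t}=\alpha_{t}$ for almost all $t$. This is \eqref{vol}. Continuity
of $\mu(A_{t})$ and continuity of $I_{A_{t}}$ in $L_{1,loc}$ imply continuity
in $\cS$.

By Corollary \ref{cor}, $\mu(A_{t}\triangle B_{t})$ is dominated by the
nonnegative martingale $\mu((A\cup B)_{t})-\mu((A\cap B)_{t})$, which gives
\eqref{stab}. It follows that the flow can be chosen as a Borel function of
$(A,w)$. Since Theorem \ref{th max} allows random initial values,
$A_{s+\cdot}$ coincides with this function evaluated at
$(A_{s},w_{s+\cdot}-w_{s})$. This is the Markov property. \qed

\medskip
{\bf Proof of Theorem \ref{th dual}}. (i) As in \cite{MP}, we weight the flow
by its volume. On the canonical space of $w$, let $Q^{A}$ be the measure
whose density on $\sigma(w_{s},s\leq t)$ is $\mu(A_{t})/\mu(A)$. Under
$Q^{A}$ the volume never vanishes. By \eqref{vol} and Girsanov's theorem
$$
b_{t}=w_{t}-\int_{0}^{t}\frac{\Per A_{s}}{\mu(A_{s})}\,ds
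$$
is a Wiener process. Hence $D_{t}=A_{t}$ solves \eqref{dual}. Being a Doob
transform, it is Markov, with semigroup
$$
Q_{t}F(A)=E[\mu(A_{t})F(A_{t})]/\mu(A).
$$
By \eqref{stab} and the continuity of $\mu(A_{t})$ in $L_{1}(\Omega)$, the
function $Q_{t}F(A)$ is continuous in $(t,A)$ if $F$ is bounded and
continuous on $\cS_{+}$.

Conversely, let $D$ be any solution. Let $\tau$ be the first time at which
$t+\int_{0}^{t}\mu(D_{s})^{-2}\,d\theta_{s}$ reaches a given level $l$. A
Girsanov transformation removes the additional drift up to $\tau$ and turns
$D$ into a flow up to $\tau$ driven by a Wiener process $w$. By Theorem
\ref{th flow} (ii), $D_{t}=A_{t}$ for $t\leq\tau$. By \eqref{vol}, the
density of the original measure with respect to the new one is
$\mu(A_{\tau})/\mu(A)$. Thus the law of $D$ stopped at $\tau$ is determined,
and we let $l\to\infty$.

(ii) By Theorem \ref{th flow} (iii) and Lemma \ref{lem vol}, for bounded
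Borel $f$
\begin{equation}\label{inter}
E^{Q^{A}}\pi_{D_{t}}(f)=(f,T_{t}I_{A})/\mu(A)=\pi_{A}(T_{t}^{*}f).
\end{equation}
We apply the coupling of \cite{DF} on a time grid and pass to the limit
(cf.\ \cite{CM}). Fix $h=2^{-l}$. For $B\in\cS_{+}$ let $\Gamma_{B}$ be the
joint law of the path $(D_{s})_{0<s\leq h}$ under $Q^{B}$ and of a point $y$
sampled from $\pi_{D_{h}}$. By \eqref{inter} the law of $y$ is
$\pi_{B}T_{h}^{*}$.

Let $X$ be the diffusion generated by $L^{*}$ with initial law $\pi_{A}$.
Suppose that $D$ has been constructed up to time $kh$ and that \eqref{link}
holds for $t=kh$. Using independent randomness, sample the next piece of $D$
from the conditional law of the path under $\Gamma_{D_{kh}}$ given
$y=X_{(k+1)h}$. Given $D$ up to time $kh$, the point $X_{(k+1)h}$ has law
$\pi_{D_{kh}}T_{h}^{*}$, so that the new piece and this point have joint law
$\Gamma_{D_{kh}}$. By induction, $D$ has the required law, and for all grid
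times $t>0$
\begin{equation}\label{test}
Ef(X_{t})F=E\pi_{D_{t}}(f)F,\qquad Ef(X_{t+s})G=E\,T_{s}^{*}f(X_{t})G .
\end{equation}
Here $s\geq0$, the function $f$ is bounded and continuous, and $F$ and $G$
are bounded continuous functions of finitely many values of $D$ and of
$(X,D)$, respectively, at times in $(0,t]$.

The laws of $(X,D)$ on $C([0,\infty),M)\times C((0,\infty),\cS_{+})$ have
marginals that do not depend on $l$. Hence they are tight. The functions
$B\mapsto\pi_{B}(f)$ and $T_{s}^{*}f$ are continuous. Therefore any limit law
satisfies \eqref{test} for dyadic $t$ and, by continuity of paths, for all
$t$. This proves (ii).

(iii) By \eqref{vol} and It\^o's formula, $\mu(D_{t})^{2}-3\theta_{t}$ is a
local martingale with quadratic variation
$4\int_{0}^{t}\mu(D_{s})^{2}\,d\theta_{s}$. In the clock $\theta$ this is the
martingale problem for the squared three-dimensional Bessel process. If
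$\theta_{\infty}<\infty$, we continue that process with an independent Wiener
process. \qed

\medskip
{\bf Proof of Theorem \ref{th point}}. We use the Sobolev and Rellich
theorems for H\"ormander vector fields \cite{CDG}, \cite{GN}, which are
classical in the elliptic case. After a partition of unity they state that,
for each compact $K$, there is $q>1$ such that the set
\begin{equation}\label{sob}
\{f:\ \supp f\subset K,\ |Vf|(M)+\|f\|_{1}\leq1\}
\end{equation}
is bounded in $L_{q}$ and relatively compact in $L_{1}$.

We also use the Green function of $R$. For any starting point it is at most
$2r$, and it is at most $2r(1-r)$ if $R$ starts in $[0,1]$ and is killed at
$1$. By Theorem \ref{th dual} (iii), for Borel $g\geq0$,
\begin{equation}\label{green}
E\int_{0}^{\infty}g(\mu(D_{s}))(\Per D_{s})^{2}\,ds
\leq2\int_{0}^{\infty}rg(r)\,dr .
\end{equation}

(i) Let $A^{i}$ be coordinate balls shrinking to $x$ and let $D^{i}$ be the
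solutions starting from them. Fix $t>0$ and let $S$ be uniform on $[0,t]$ and
independent of $D^{i}$. We claim that the laws of $D^{i}_{S}$ are tight in
$\cS_{+}$.

Take $h_{j}$ as in the proof of Lemma \ref{lem vol}. Since
$T_{s}^{*}h_{j}\leq e^{s}h_{j}$, equation \eqref{inter} gives
$$
\limsup_{i\to\infty}E\pi_{D^{i}_{S}}(h_{j})\leq e^{t}h_{j}(x).
$$
The right-hand side tends to zero as $j\to\infty$, and $h_{j}=1$ outside a
compact set. Hence the measures $E\pi_{D^{i}_{S}}$ are tight. By Chebyshev's
inequality, for each $\eta>0$ there is a tight family $\Pi$ of probability
measures on $M$ such that $P(\pi_{D^{i}_{S}}\in\Pi)\geq1-\eta$ for all $i$.

Choose a compact set $K$ to which every member of $\Pi$ gives mass at least
$1/2$. If $\pi_{B}\in\Pi$, then $\mu(B)\leq2\mu(B\cap K)\leq r_{1}:=2\mu(K)$.
Applying \eqref{sob} to $\zeta_{j}I_{B}$ with $K\subset G_{j}$, we also get
$$
\mu(B)^{1/q}\leq N(\Per B+\mu(B)).
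$$
Thus $\Per B\geq c\mu(B)^{1/q}$ if $\pi_{B}\in\Pi$ and $\mu(B)$ is small. Now
use \eqref{green} with $g(r)=r^{-2/q}I_{r\leq\delta}$ and with
$g(r)=I_{r\leq r_{1}}$. For small $\delta$ we obtain
\begin{align*}
P(\pi_{D^{i}_{S}}\in\Pi,\ \mu(D^{i}_{S})\leq\delta)&\leq N\delta^{2-2/q}/t,\\
P(\pi_{D^{i}_{S}}\in\Pi,\ \Per D^{i}_{S}>1/\delta)&\leq r_{1}^{2}\delta^{2}/t .
\end{align*}
The family
$\{B:\pi_{B}\in\Pi,\ \mu(B)\geq\delta,\ \Per B\leq1/\delta\}$ is relatively
compact in $\cS_{+}$, by \eqref{sob}, the tightness of $\Pi$, and the bound
$\mu(B)\leq r_{1}$. The claim follows.

The law of $D^{i}_{t}$ is $EQ_{t-S}(D^{i}_{S},\cdot)$ and the kernel
$Q_{s}(B,\cdot)$ is weakly continuous in $(s,B)$. Hence the laws of
$D^{i}_{t}$ are tight as well. Choose a subsequence along which they converge
for all $t=1/k$. By the same continuity, the limits are carried into one
another by $Q_{s}$. Kolmogorov's extension theorem now gives a continuous
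Markov process $D_{t}$, $t>0$, with semigroup $Q_{t}$. By \eqref{inter},
\begin{equation}\label{entr}
E\pi_{D_{t}}(f)=T_{t}^{*}f(x).
\end{equation}

For $\phi\in C_{0}^{\infty}(M)$ the process
$\pi_{D_{t}}(\phi)-\int_{0}^{t}\pi_{D_{s}}(L^{*}\phi)\,ds$ is a bounded
continuous martingale on $(0,1]$, again by \eqref{inter}. So
$\pi_{D_{t}}(\phi)$ converges almost surely as $t\downarrow0$. Its limit is
$\phi(x)$, as is seen from \eqref{entr} with $f=|\phi-\phi(x)|$. Thus
$\pi_{D_{t}}\to\delta_{x}$. Also $\mu(D_{t})\to0$, because
$\mu(D_{t})\leq\mu(U)/\pi_{D_{t}}(U)$ for any neighborhood $U$ of $x$.

Estimate \eqref{green} holds for the integral over $[s,\infty)$ with any
$s>0$, and hence as it stands. With $g=I_{[0,1]}$ it shows that
$\theta_{t}<\infty$. The process $\mu(D_{t})^{2}-3\theta_{t}$ therefore
extends continuously by zero at $t=0$. Stopped when $\mu(D_{t})+\theta_{t}$
reaches a given level, it is a bounded martingale on $(0,\infty)$ and hence
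on $[0,\infty)$. The proof of Theorem \ref{th dual} (iii) now applies. The
proof of Theorem \ref{th dual} (ii) applies too, with \eqref{entr} in place
of \eqref{inter} on the first interval of the grid.

(ii) By \eqref{sob} with $K=M$ and the lower semicontinuity of the perimeter,
$J$ is lower semicontinuous and the infimum defining it is attained. If
$\Per B=0$, then $I_{B}$ is annihilated by $V_{1},\dots,V_{n}$ and all their
brackets, and so is constant. Hence $J>0$ on $(0,1)$. Applying \eqref{sob} to
$I_{B}$ and $1-I_{B}$ for $r$ near $0$ and $1$, we find that
$J(r)\geq c\min(r,1-r)^{1/q}$. Since $q>1$, the integral in \eqref{cover} is
finite. Furthermore,
$$
\tau_{M}\leq\int_{0}^{\tau_{M}}J^{-2}(\mu(D_{t}))\,d\theta_{t}
\leq\int_{0}^{\inf\{s:R_{s}=1\}}J^{-2}(R_{s})\,ds ,
$$
and \eqref{cover} follows.

For the flow, $1-\mu(A_{t})$ is a nonnegative martingale and stays at zero
once it gets there. Hence $D_{t}=M$ for $t\geq\tau_{M}$. Let $\tau^{l}$ be
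the first multiple of $2^{-l}$ exceeding $\tau_{M}$. By applying \eqref{link}
on each event $\{\tau^{l}=k2^{-l}\}$ we get
$Ef(X_{\tau^{l}})g(\tau_{M})=(1,f)Eg(\tau_{M})$ for bounded continuous $f$
and $g$. It remains to let $l\to\infty$. \qed

\section{Noise of arbitrary intensity}\label{sec fat}

For $\varepsilon\neq1$ the curvature does not drop out in Remark
\ref{rem geom}, and we turn to the level set equation
\begin{equation}\label{level}
du=\tfrac12|\nabla u|\dive\frac{\nabla u}{|\nabla u|}\,dt
+|\nabla u|\circ d\xi_{t}\quad\text{in }\bR^{d},\qquad u_{0}=f .
\end{equation}
Here $d\geq2$, $f$ is bounded and uniformly continuous, and all driving paths
start at zero.

For $\xi\in C^{1}$ the following facts are known \cite{GGIS}, \cite{BSS}.
Problem \eqref{level} has a unique viscosity solution $u_{t}=S_{t}^{\xi}f$
that is bounded and uniformly continuous on finite time intervals. It
dominates every subsolution of this class whose initial value is at most $f$.
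Moreover,
\begin{equation}\label{prop}
S^{\xi}_{t}(\chi\circ f)=\chi\circ S^{\xi}_{t}f,\quad
S^{-\xi}_{t}(-f)=-S^{\xi}_{t}f,\quad
S^{\xi}_{t+s}=S_{s}^{\xi_{t+\cdot}-\xi_{t}}S^{\xi}_{t},
\end{equation}
where $\chi$ is any continuous nondecreasing function. The solution of
\cite{LS} is the extension of $S^{\xi}_{t}f$ by continuity to continuous
paths $\xi$. The existence of this extension is recovered in Lemma
\ref{lem dist} below.

\begin{theorem}\label{th fat}
Let $\limsup_{|x|\to\infty}f(x)<0$. Assume that there is a constant $N_{0}$
such that, for all small $\rho>0$, each point of $\{f\geq0\}$ lies within
distance $N_{0}\rho$ of the center of a closed ball of radius $2\rho$ on
which $f>0$. Let $\varepsilon>0$ and $u_{t}=S_{t}^{\varepsilon w}f$. Then
$$
P(u_{t}(x)=0)=0\quad\text{for all }t>0,\ x\in\bR^{d}.
$$
In particular, for each $t>0$ the set $\{u_{t}=0\}$ almost surely has
Lebesgue measure zero. Almost surely it has empty interior for all $t$ at
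once.
\end{theorem}

\begin{remark}
The hypothesis holds if $\{f>0\}$ is a finite union of bounded Lipschitz
domains and $\{f\geq0\}$ is its closure. This covers smooth closed
hypersurfaces, touching balls, and the figure eight. By the Cameron--Martin
theorem the conclusion survives the addition of a locally square integrable
deterministic forcing $g(t)\,dt$ to \eqref{smcf}. We do not prove here that
for $\varepsilon=1$ the sets $\{u_{t}>0\}$ coincide with the flow of Theorem
\ref{th flow}.
\end{remark}

The proof rests on a comparison of solutions driven by different paths, of
the kind used in \cite{DLN}. Put $f^{[r]}(x)=\max_{|y|\leq r}f(x+y)$, and let
$B_{r}(x)$ denote the closed ball.

\begin{lemma}\label{lem dist}
Let $\xi$ and $\eta$ be continuous paths.

(i) If $r_{s}:=r_{0}+\eta_{s}-\xi_{s}>0$ on $[0,t]$, then
$(S_{t}^{\xi}f)^{[r_{t}]}\leq S_{t}^{\eta}(f^{[r_{0}]})$.

(ii) Let $t\leq\rho^{2}/d$. If $f\geq a$ on $B_{2\rho}(x)$ and $\eta>-\rho$
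on $[0,t]$, then $S_{t}^{\eta}f\geq a$ on $B_{\rho+\eta_{t}}(x)$. If
$f\leq a$ on $B_{2\rho}(x)$ and $\xi<\rho$ on $[0,t]$, then
$S_{t}^{\xi}f(x)\leq a$.
\end{lemma}

Proof. (i) First let $\xi,\eta\in C^{1}$. Put $u(s,\cdot)=S_{s}^{\xi}f$ and
$U(s,x)=\max_{|e|\leq1}u(s,x+r_{s}e)$. Suppose that $\phi$ is smooth and
$U-\phi$ has a local maximum at $(s_{0},x_{0})$. Let $e_{0}$ be a maximizer
in the definition of $U(s_{0},x_{0})$ and put $y_{0}=x_{0}+r_{s_{0}}e_{0}$.
Then $u(s,y)-\phi(s,y-r_{s}e_{0})$ has a local maximum at $(s_{0},y_{0})$.
Hence at $(s_{0},x_{0})$
$$
\partial_{s}\phi-\dot r\,e_{0}\cdot\nabla\phi
\leq F(\nabla\phi,\nabla^{2}\phi)+\dot\xi\,|\nabla\phi|,
$$
where $F$ is the upper semicontinuous envelope of the curvature term in
\eqref{level}. Next, $U(s_{0},y_{0}-r_{s_{0}}e)\geq U(s_{0},x_{0})$ for
$|e|\leq1$. Therefore $e_{0}$ is a local minimizer of
$\phi(s_{0},y_{0}-r_{s_{0}}e)$ on the unit ball, which gives
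$e_{0}\cdot\nabla\phi=|\nabla\phi|$. Since $\dot\xi+\dot r=\dot\eta$, we see
that $U$ is a subsolution of the equation driven by $\eta$, and (i) follows.

In particular, $|S_{t}^{\xi}f-S_{t}^{\eta}f|\leq\omega(r_{0})$ whenever
$r_{0}>\max_{[0,t]}|\xi-\eta|$, where $\omega$ is the modulus of continuity
of $f$. Thus $S_{t}^{\xi}f$ extends by continuity to continuous paths.
Monotonicity in $f$, the relations \eqref{prop}, and assertion (i) are
preserved in the limit.

(ii) Put $g(y)=\min_{B_{\rho}(y)}f$. Then $g\geq a$ on $B_{\rho}(x)$ and
$g^{[\rho]}\leq f$. The functions $\chi(\rho^{2}-|y-x|^{2}-(d-1)s)$, with
$\chi$ bounded, continuous, and nondecreasing, solve \eqref{level} with
$\xi=0$. Comparison with them shows that $S_{t}^{0}g(x)\geq a$. Now apply (i)
to $g$ with $\xi=0$ and $r_{0}=\rho$. The second assertion follows by
changing signs. \qed

\medskip
{\bf Proof of Theorem \ref{th fat}}. Let $\xi=\varepsilon w$ and let $\eta$
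be an independent copy of $\xi$. Put $\rho_{k}=2^{-k}$,
$t_{k}=\rho_{k}^{2}/d$, and
$$
\Gamma_{k}=\{\xi<\rho_{k}\text{ and }\eta>-\rho_{k}\text{ on }[0,t_{k}],\
\eta_{t_{k}}>(N_{0}+1)\rho_{k}\}.
$$
By scaling, $P(\Gamma_{k})$ is a positive number independent of $k$. By
Fatou's lemma and Blumenthal's law, almost surely infinitely many
$\Gamma_{k}$ occur.

Fix $t>0$. Take $k_{0}$ so large that $t_{k_{0}}<t$ and the hypothesis on $f$
holds for $\rho\leq\rho_{k_{0}}$. Suppose that $\Gamma_{k}$ occurs for some
$k\geq k_{0}$, and put $g=S^{\xi}_{t_{k}}f$ and $g'=S^{\eta}_{t_{k}}f$. If
$g(x)\geq0$, then by Lemma \ref{lem dist} (ii) the ball $B_{2\rho_{k}}(x)$
meets $\{f\geq0\}$. Hence $|x-z|\leq(N_{0}+2)\rho_{k}$ for some $z$ such that
$f>0$ on $B_{2\rho_{k}}(z)$. By the same lemma, $g'(x)>0$.

The lemma also shows that $\limsup_{|x|\to\infty}g(x)<0$. By compactness
there is $\delta>0$ such that $g'\geq\delta$ on $\{g\geq-\delta\}$. Take a
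continuous nondecreasing $\chi$ equal to $\min(\inf g',0)$ on
$(-\infty,-\delta]$ and to $\delta$ on $[0,\infty)$. Then
$\chi\circ g\leq g'$. By \eqref{prop}, for every continuous path $\vartheta$
and $s\geq0$,
\begin{equation}\label{order}
\{S^{\vartheta}_{s}g\geq0\}\subset\{S^{\vartheta}_{s}g'>0\}.
\end{equation}

For $l>k_{0}$ let $\gamma_{l}$ be the smallest of the times $t_{k}$,
$k_{0}\leq k\leq l$, for which $\Gamma_{k}$ occurs, and let
$\gamma_{l}=\infty$ if there is none. This is a stopping time, and
$P(\gamma_{l}=\infty)\to0$ as $l\to\infty$. Let $\eta^{l}$ coincide with
$\eta$ up to $\gamma_{l}$ and have the increments of $\xi$ afterwards. By
L\'evy's characterization, $\eta^{l}$ has the same law as $\xi$. By
\eqref{prop} and \eqref{order}, on the event $\{\gamma_{l}<\infty\}$ the
inequality $S_{t}^{\xi}f(x)\geq0$ implies $S_{t}^{\eta^{l}}f(x)>0$. Therefore
$$
P(u_{t}(x)\geq0)\leq P(u_{t}(x)>0)+P(\gamma_{l}=\infty).
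$$
Letting $l\to\infty$, we get $P(u_{t}(x)=0)=0$. The assertion about Lebesgue
measure follows by Fubini's theorem.

Finally, suppose that at some time $t$ the function $u_{t}$ vanishes on a
ball $B_{3\rho}(x)$. By Lemma \ref{lem dist} (ii) with $a=0$, the function
$u_{s}$ vanishes on $B_{\rho}(x)$ for all $s>t$ close to $t$. Then $u$
vanishes at a point with rational coordinates and positive time, which is an
event of probability zero. \qed

\end{document}
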